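\documentclass[12pt,reqno]{amsproc}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Lk}{\mathbf{Lk}}
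\newcommand{\id}{\mathrm{id}}
\newcommand{\set}[1]{\left\{#1\right\}}

\begin{document}

\title{Topological Equisingularity is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide whether a one-parameter family of complex hypersurface singularities, given by a polynomial with rational coefficients, is topologically equisingular. This holds in a fixed number of variables, and for every notion of equisingularity between constancy of the abstract topological type and topological right-triviality. Topological triviality is also undecidable for families of isolated singularities of higher codimension. It follows that the coarsest equisingular stratification of a complex projective variety cannot be computed, and that no computable invariant plays the role of the Milnor number for non-isolated singularities.

\smallskip\noindent{\bf Mathematics Subject Classification:} 32S15, 32S60, 14B05, 14Q20, 03D35.
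\end{abstract}

\maketitle

\section*{Introduction}

One stratifies a variety in order to group together the points at which it looks the same. Much of singularity theory has grown out of attempts to read this sameness from equations: Whitney's conditions, Zariski's discriminants, and Teissier's polar multiplicities all serve that purpose. Each supplies a condition which can be checked, and each condition implies that the local topology stays constant. Each is also stronger than the conclusion it was designed to deliver. We show here that this loss is unavoidable.

\subsection*{Topological Equisingularity} Let $X$ be a complex projective variety, and let $G$ be the group of homeomorphisms of $X$ which are isotopic to the identity. By the Thom-Mather theory \cite{mather}, every connected stratum of a Whitney stratification lies in a single $G$-orbit. The orbits therefore form a finite partition of $X$ into constructible sets, which we call the {\bf topological stratification} of $X$. It is the coarsest partition whose pieces are equisingular in this sense. Helmer and Nanda \cite{hn} use such homogeneity to motivate Whitney's Condition (B), and several algorithms for computing Whitney stratifications have been described \cite{rannou,dj,hn,hm}. But even the minimal Whitney stratification can be strictly finer than the topological one \cite{bs}. To find the latter, one must decide which Whitney strata to merge.

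The basic instance of this task is the equisingularity problem, which goes back to Zariski \cite{zariski}. Given a polynomial $F(x,t)$, one asks whether the topology of the hypersurface germ $\set{F(x,t)=0}$ at $x=0$ changes as $t$ moves away from zero.

\subsection*{Vanishing Cobordisms} When these germs have isolated singularities, the problem has an effective solution: the topology is constant precisely when the Milnor number is constant. The argument of L\^e and Ramanujam \cite{lr} examines the cobordism between the link of the special fiber and the link of a nearby fiber. Constancy of the Milnor number makes this cobordism homologically trivial. In four or more variables it is also simply connected, and hence a product.

One might hope that something similar always happens. The two germs being compared are tied together by a holomorphic degeneration, and vanishing cycles obey strong positivity constraints. Our examples defeat this hope by making the vanishing cobordism homologically trivial, while its homotopical triviality depends on whether a prescribed word represents the identity in a finitely presented group.

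\subsection*{This Paper} The notions used below are recalled in Section \ref{sec:families}. Right-triviality is the strongest of the usual forms of topological equisingularity, and constant type is the weakest. Here is our main result.

\begin{theorem*}
Let $\Gamma$ be a finitely presented group. There is an algorithm which assigns to each word $w$ in its generators a family $\cX$ of $12$-dimensional isolated singularities defined over $\QQ$, and a polynomial $F \in \QQ[x_1,\ldots,x_{993},t]$ defining a family $\cH$ of reduced hypersurface germs, with the following properties.
\begin{enumerate}
\item If $w=1$ in $\Gamma$, then $\cX$ is topologically trivial and $F$ is topologically right-trivial at $t=0$.
\item If $w \neq 1$ in $\Gamma$, then for every $t \neq 0$ the germ $(X_t,0)$ is not homeomorphic to $(X_0,0)$, and the germ $(H_t,0)$ is not homeomorphic to $(H_0,0)$.
\item The origin is a stratum of the topological stratification of the projective closure $\overline{\cH} \subset \PP^{994}$ if and only if $w \neq 1$ in $\Gamma$.
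\end{enumerate}
Consequently, topological equisingularity is undecidable both for families of complex hypersurface germs and for families of isolated complex singularities, and no algorithm computes the topological stratification of a complex projective hypersurface.
\end{theorem*}

The last sentence follows by taking $\Gamma$ to have unsolvable word problem \cite{novikov,boone}. Since the two cases lie at opposite extremes, the conclusion does not depend on whether one requires homeomorphisms to be ambient, or to vary continuously with $t$. We also deduce that no computable invariant characterizes equisingularity by its constancy (Corollary \ref{cor:invariants}), and we show that constancy of topological type is not preserved by Galois conjugation (Proposition \ref{prop:galois}).

We have made no effort to minimize the numbers $12$ and $993$, and we do not determine the smallest dimensions in which undecidability occurs. Nor do we settle whether one can recognize the topological manifolds among complex varieties.

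\subsection*{Related Work} For isolated hypersurface singularities, the L\^e-Ramanujam theorem was strengthened to right-triviality by Timourian \cite{timourian} and King \cite{king}; the missing case of three variables is treated in the recent preprint \cite{openai}. For non-isolated singularities, Massey introduced the L\^e numbers as a replacement for the Milnor number \cite{massey}. Fern\'andez de Bobadilla showed that their constancy implies equisingularity when the critical set is a curve \cite{fdb2}, but not in general \cite{fdb1}. That result rules out one candidate list of invariants; ours rules out every computable one.

Over the real numbers, undecidability of local topology follows from Novikov's theorem on the recognition of spheres (see \cite{poonen}), because every finite polyhedron is semialgebraic. Complex varieties are far more constrained. Simpson \cite{simpson} realized every finitely presented group as the fundamental group of an irreducible singular projective variety, and Kapovich and Koll\'ar \cite{kk} did the same for links of isolated singularities. These theorems concern individual spaces rather than degenerations. From \cite{kk,kollar} we borrow the strategy of building a singularity by first prescribing the exceptional set of a resolution; allowing that set to have high codimension makes the construction short enough to carry out in families.

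The family of surfaces in Section \ref{ssec:twist} is the homology fiber bundle found by Corr\^ea and Koll\'ar \cite{ck}. Our contribution there is to glue it to a variety which kills its monodromy exactly when $w=1$. The passage from invertible cobordisms to topological triviality is in the spirit of King \cite{king}, and uses engulfing ideas from \cite{brown} and \cite[Essay II]{ks}.

\subsection*{Outline} Section \ref{sec:families} fixes terminology. In Section \ref{sec:contract} we contract a family of projective varieties to a family of isolated singularities, and in Section \ref{sec:trivial} we give a criterion for the result to be topologically trivial. The word $w$ is encoded in a family of projective surfaces in Section \ref{sec:words}. Section \ref{sec:hyper} converts arbitrary families into families of hypersurfaces. We assemble these constructions and prove the main theorem in Section \ref{sec:reduction}. Finally, Section \ref{sec:criteria} treats numerical and algebraic criteria for equisingularity.

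\section{Families of Singularities}\label{sec:families}

Varieties may be reducible, and they carry the Euclidean topology. Semialgebraic sets can be triangulated compatibly with finitely many subsets, so we freely apply to them the theorems of van Kampen, Mayer-Vietoris and Whitehead. If a space $U$ maps to $\CC$, then $U_t$ and $U_Q$ denote its parts over a point $t$ and a subset $Q$.

\begin{definition}
A {\bf family of germs} is an algebraic set $\cX \subset \CC^m \times \CC$ containing the line $Y := \set{0} \times \CC$; its fibers are written $X_t \subset \CC^m$. It is a {\bf family of isolated singularities} of dimension $n$ if $\cX$ is irreducible and $\cX - Y \to \CC$ is smooth of relative dimension $n$. We say that a family of germs
\begin{enumerate}
\item has {\bf constant type} at $t_0$ if the germs $(X_t,0)$ and $(X_{t_0},0)$ are homeomorphic for all $t$ near $t_0$; and that it
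\item is {\bf topologically trivial} at $t_0$ if there is a germ at $(0,t_0)$ of a homeomorphism $X_{t_0} \times \CC \to \cX$ which preserves $t$ and fixes $Y$.
\end{enumerate}
\end{definition}

\begin{definition}
A polynomial $F(x,t) = F_t(x)$ vanishing on $Y$ is {\bf (topologically) right-trivial} at $t_0$ if there is a germ at $(0,t_0)$ of a homeomorphism $(x,t) \mapsto (\Psi_t(x),t)$ of $\CC^m \times \CC$ with $\Psi_t(0)=0$ and $F_t \circ \Psi_t = F_{t_0}$.
\end{definition}

Right-triviality of $F$ implies topological triviality of $\set{F=0}$, which implies constant type. The embedded versions of the last two notions also lie between these extremes.

Let $Z \subset X$ be a closed semialgebraic subset of a semialgebraic set, and let $p \in Z$. By the conic structure theorem, the intersections of $X-Z$ with small balls about $p$ include into each other by homotopy equivalences. We write $\Lk_p(X,Z)$ for their common homotopy type. Interleaving two systems of neighbourhoods shows that it depends only on the homeomorphism type of the germ of $(X,Z)$ at $p$. We will also use three standard facts.

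\begin{enumerate}
\item[(T1)] {\bf Neighbourhoods} \cite{durfee}. Let $\rho \geq 0$ be a proper smooth semialgebraic function on a smooth semialgebraic manifold, with zero set $E$. For all small $\epsilon>0$, the set $N = \set{\rho \leq \epsilon}$ is a compact manifold with boundary, $N-E$ is homeomorphic to $\partial N \times [0,\infty)$, and $E \hookrightarrow N$ is a homotopy equivalence.
\item[(T2)] {\bf General position.} Removing a closed semialgebraic set of real codimension at least $4$ from the interior of a smooth semialgebraic manifold does not change $\pi_0$, $\pi_1$ or $H_2$.
\item[(T3)] {\bf The weak $h$-cobordism theorem} \cite{stallings}. If $V$ is a compact smooth manifold of dimension at least $6$ with $\partial V = L \sqcup L'$, and both $L \hookrightarrow V$ and $L' \hookrightarrow V$ are homotopy equivalences, then $V-L'$ is homeomorphic to $L \times [0,\infty)$.
\end{enumerate}

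\section{Contracting Projective Varieties}\label{sec:contract}

Fix $k \geq 2$, and let $\cE \subset \PP^k \times \CC$ be a closed subvariety whose fibers $E_t$ are nonempty and connected. Choose polynomials $e_1(p,t),\ldots,e_c(p,t)$ with zero set $\cE$, all homogeneous of the same degree $d$ in $p = (p_0,\ldots,p_k)$. Set $r := c+k$ and $m := (k+1)r$.

We write points in the total space of the bundle $\cO_{\PP^k}(-1)^{\oplus r}$ as pairs $(p,s)$ with $p \neq 0$ and $s \in \CC^r$, modulo $(p,s) \sim (\lambda p,\lambda^{-1}s)$. This total space is embedded as a closed subvariety of $\PP^k \times \CC^m$ by $(p,s) \mapsto ([p], p \otimes s)$. Let $W$ be the variety of all $(p,s,t)$ satisfying
\begin{equation}\label{eq:W}
\sum_{j=0}^k p_j^{d+1} s_{i+j} = e_i(p,t) \qquad \text{for } 1 \leq i \leq c.
\end{equation}
Both sides scale by $\lambda^d$, so $W$ is well-defined. It meets the zero section $\set{s=0}$ in $\cE$.

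\begin{definition}
The {\bf contraction} of $\cE$ is the image $\cX \subset \CC^m \times \CC$ of the map $\kappa: W \to \CC^m \times \CC$ given by $\kappa(p,s,t) = (p \otimes s,t)$.
\end{definition}

The map $\kappa$ is proper, it sends $\cE$ onto $Y$, and it restricts to an isomorphism $W - \cE \to \cX - Y$, because a nonzero tensor $p \otimes s$ determines $[p]$.

\begin{proposition}\label{prop:contract}
The contraction $\cX$ is a family of isolated singularities of dimension $2k$. Moreover:
\begin{enumerate}
\item there is a manifold $M$ of real dimension $4k$ and a semialgebraic diffeomorphism $W \simeq M \times \CC$ which preserves $t$;
\item both $\Lk_0(X_t,0)$ and $\Lk_{(0,t)}(\cX,Y)$ have the same $\pi_1$ and $H_2$ as $E_t$.
\end{enumerate}
\end{proposition}
\begin{proof}
The rows of the coefficient matrix of \eqref{eq:W} are successive shifts of one nonzero vector, so they are linearly independent. Thus $W \to \PP^k \times \CC$ is a bundle of affine spaces of dimension $k$. In particular, $W$ is irreducible and smooth over $\CC$ of relative dimension $2k$, which gives the first claim. The solutions of the homogeneous system form a vector bundle $M \to \PP^k$ which does not depend on $t$. Subtracting from $s$ the solution of \eqref{eq:W} of least norm gives the diffeomorphism in (1).

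For (2), apply (T1) to $|p \otimes s|^2$ on $W_t$, and to $|p \otimes s|^2 + |t'-t|^2$ on $W$. It shows that the preimage of a small ball in $X_t$, or in $\cX$, is homotopy equivalent to $E_t$. We then remove $E_t$, or $\cE$, which has real codimension at least $2k \geq 4$, and conclude by (T2).
\end{proof}

\section{A Criterion for Topological Triviality}\label{sec:trivial}

We begin by showing that a family of open collars is trivial. No compatibility between the collar structures of different fibers is assumed.

\begin{lemma}\label{lem:collar}
Let $N$ be a compact manifold with boundary $L$, let $\Delta \subset \CC$ be a closed disc, and let $U \subset N \times \Delta$ be an open set containing $L \times \Delta$. If each fiber $U_t$ is homeomorphic to $L \times [0,\infty)$, then $U$ is homeomorphic over $\Delta$ to $U_{t_0} \times \Delta$ for any $t_0 \in \Delta$.
\end{lemma}
\begin{proof}
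Choose an open collar $O' \simeq L \times [0,1)$ of $L$ in $N$ with $O := O' \times \Delta \subset U$, and identify $\Delta$ with a square. A {\em move} is a homeomorphism of $U$ which preserves $t$. Call a compact set $Q \subset \Delta$ {\em good} if for all compact $A \subset O$ and $C \subset U$ there is a move $h$ which fixes $A$ pointwise and satisfies $h(C_Q) \subset O$. A union of two good sets $Q_1, Q_2$ is good: choose $h_1$ for $Q_1$ and $(A,C)$, choose $h_2$ for $Q_2$ and $(A \cup h_1(C_{Q_1}), h_1(C))$, and take $h_2h_1$.

{\em Step 1: points are good.} Fix $A$, $C$ and $t$, and let $A' \subset O'$ be the projection of $A$. Fix a product structure on $U_t$, and let $L[a] \subset U_t$ correspond to $L \times [0,a]$. Pick $\epsilon>0$ with $L[2\epsilon] \subset O'$. Sliding along the lines of $O'$ gives a homeomorphism $\sigma$ of $N$, with compact support in $O'$, such that $\sigma(A') \subset L[\epsilon]$. Sliding along the lines of $U_t$ gives a compactly supported isotopy $\mu_s$ of $U_t$, starting at the identity, which fixes $L[\epsilon]$ and has $\mu_1(\sigma C_t) \subset L[2\epsilon]$. Then $k_s := \sigma^{-1}\mu_s\sigma$ is an isotopy of $N$ with compact support in $U_t$; it fixes $A'$, and $k_1(C_t) \subset O'$.

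By compactness there is an open neighbourhood $T$ of $t$ such that, for each $t' \in T$, the support of $k_s$ lies in $U_{t'}$ and $k_1(C_{t'}) \subset O'$. For any continuous $\lambda:\Delta \to [0,1]$ supported in $T$, the map
\begin{equation}\label{eq:move}
(x,t') \mapsto (k_{\lambda(t')}(x),t')
\end{equation}
is a move fixing $A$. Taking $\lambda(t)=1$ shows that $\set{t}$ is good.

{\em Step 2: segments and squares are good.} Let $Q$ be a segment or a square, and assume the claim in lower dimensions. Given $A$ and $C$, subdivide $Q$ into small closed segments or squares $Q_i$, each contained in a neighbourhood $T_i$ from Step 1 with isotopy $k^i_s$. The union $R$ of the relative boundaries of the $Q_i$ is good. Consider the compact sets
\[
C^+ := \bigcup_{i} \bigcup_{0 \leq s \leq 1} (k^i_s \times \id)(C_{Q_i}) \subset U \quad \text{and} \quad A^+ := A \cup \bigcup_i (k^i_1 \times \id)(C_{Q_i}) \subset O.
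\]
There is a move $h'$ fixing $A^+$ with $h'(C^+_R) \subset O$. Hence $h'(C^+_{R'}) \subset O$ for some open neighbourhood $R'$ of $R$. Choose functions $\lambda_i$ equal to $1$ on $Q_i - R'$, with pairwise disjoint supports, so that the support of $\lambda_i$ lies in $T_i$ and misses $Q_j$ for $j \neq i$. Let $h$ be the composite of the corresponding moves \eqref{eq:move}. Then $h(C_Q) \subset C^+$ and $h(C_{Q-R'}) \subset A^+$. Therefore $h'h$ fixes $A$ and carries $C_Q$ into $O$. In particular, $\Delta$ is good.

{\em Step 3: passing to a limit.} Choose increasing compact exhaustions $\varnothing = C_0, C_1, \ldots$ of $U$ and $A_1, A_2, \ldots$ of $O$, with each $C_j$ in the interior of $C_{j+1}$. Set $H_0 = \id$ and $H_j = h_jH_{j-1}$, where the move $h_j$ fixes $A_j \cup H_{j-1}(C_{j-1})$ and carries $H_{j-1}(C_j)$ into $O$. The maps $H_j$ stabilize on each compact set, so their limit $H: U \to O$ is an open embedding. It is surjective: if $a \in A_j$ and $x = H_j^{-1}(a)$, then $H_i(x) = a$ for all $i \geq j$. Thus $U \simeq O' \times \Delta$ over $\Delta$, and the result follows.
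\end{proof}

We say that $\cE$ is {\bf homotopically constant} at $t_0$ if, for every sufficiently small closed disc $\Delta$ centered at $t_0$ and every $t \in \Delta$, the inclusion $E_t \hookrightarrow \cE_\Delta$ is a homotopy equivalence.

\begin{theorem}\label{thm:trivial}
If $\cE$ is homotopically constant at $t_0$, then its contraction $\cX$ is topologically trivial at $t_0$.
\end{theorem}
\begin{proof}
Identify $W$ with $M \times \CC$. Let $N \subset M$ be a neighbourhood of $E_{t_0}$ as in (T1), and take $\Delta$ so small that $E_t$ lies in the interior of $N$ for all $t \in \Delta$. The projection $\cE_\Delta \to N$ is a homotopy equivalence, since its restriction to $E_{t_0}$ is one. Hence $E_t \hookrightarrow N$ is a homotopy equivalence for each $t \in \Delta$.

Fix such a $t$, and let $N'$ be a neighbourhood of $E_t$ as in (T1) which lies in the interior of $N$. Then $N' \hookrightarrow N$ is a homotopy equivalence, and
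\[
V := N - \mathrm{int}\, N'
\]
is a cobordism from $\partial N$ to $\partial N'$. The spaces $\partial N$, $V$ and $\partial N'$ are deformation retracts of $N - E_{t_0}$, $N - E_t$ and $N' - E_t$ respectively. By (T2), all three are connected and their inclusions into $N$ induce isomorphisms on $\pi_1$. With coefficients in the group ring $\ZZ[\pi_1N]$, excision gives $H_*(V,\partial N') = H_*(N,N') = 0$. So $\partial N' \hookrightarrow V$ is a homotopy equivalence. Poincar\'e-Lefschetz duality with the same coefficients now gives $H_*(V,\partial N) = 0$, so $\partial N \hookrightarrow V$ is one as well. Since $N - E_t$ is obtained from $V$ by attaching an open collar along $\partial N'$, fact (T3) yields
\[
N - E_t \simeq V - \partial N' \simeq \partial N \times [0,\infty).
\]

By Lemma \ref{lem:collar}, there is a homeomorphism $(N - E_{t_0}) \times \Delta \to (N \times \Delta) - \cE$ over $\Delta$. Via $\kappa$, its source and target are the complements of $\set{0} \times \Delta$ in the compact spaces $\kappa(N \times \set{t_0}) \times \Delta$ and $\kappa(N \times \Delta)$. Since $\kappa$ is proper, these are neighbourhoods of $(0,t_0)$ in $X_{t_0} \times \CC$ and in $\cX$. In either complement, a sequence converges to $(0,t)$ if and only if it leaves every compact set and its last coordinate tends to $t$. So our homeomorphism extends by the identity across $\set{0} \times \Delta$.
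\end{proof}

\section{Encoding the Word Problem}\label{sec:words}

Fix a finite connected two-dimensional simplicial complex $K$ with $\pi_1(K,v_0) = \Gamma$. Represent the word $w$ by a closed edge path $v_0, v_1, \ldots, v_\ell = v_0$, where $\ell \geq 2$ and consecutive vertices are distinct. We will use the elliptic curve
\[
B := \set{b_0^2b_2 = b_1^3 + b_2^3} \subset \PP^2,
\]
with origin $o = (1:0:0)$; its rational point $(3:2:1)$ has order six. Write $P := \pi_1(B,o) \simeq \ZZ^2$, and abbreviate $\bar b := (b_1,b_2)$. Note that $\bar b = 0$ only at $o$.

\subsection{An Elliptic Curve which Detects the Word}\label{ssec:Z}

Let $R$ be the direct sum of a vector space with basis $\set{e_v}$ indexed by the vertices of $K$, of $\ell+1$ copies $\CC^2_{(0)},\ldots,\CC^2_{(\ell)}$ of $\CC^2$, and of $\CC^2 \otimes \CC^2$. We build a surface $Z \subset \PP(R)$ in three stages.

First, let $Z'$ be the union of the coordinate points, lines and planes spanned by the simplices of $K$. It is obtained from the vertices by attaching lines at pairs of points, and then planes along triangles of lines. Since lines and planes are simply connected, van Kampen's theorem identifies $\pi_1(Z',e_{v_0})$ with the edge-path group $\Gamma$ of $K$.

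Second, let $J$ be a chain of $\ell$ projective lines, and put $\iota_i(b) := b_0e_{v_i} + \bar b_{(i)}$. Map $B \times J$ to $\PP(R)$ by the rule
\[
(b,[\lambda:\mu]) \mapsto [\lambda\, \iota_{i-1}(b) + \mu\, \iota_i(b)]
\]
over the $i$-th line. This sends $\set{o} \times J$ into $Z'$ along the path $w$. On the rest of $B \times J$ it is injective and avoids $Z'$, because the components in the summands $\CC^2_{(i)}$ determine the point of $J$, and for fixed $[\lambda:\mu]$ the rule is a linear embedding. Let $Z''$ be the union of $Z'$ with the image. As $J$ is simply connected, we have $\pi_1(Z'') = \Gamma * P$. The curves $\iota_0(B)$ and $\iota_\ell(B)$ meet only at $e_{v_0}$, and they carry a loop $a \in P$ to $a$ and $w^{-1}aw$ respectively.

Third, consider the Segre embedding $\psi: B \times B \to \PP(R)$ given by
\[
\psi(b,b') := \left[b_0b_0'\,e_{v_0} + b_0'\,\bar b_{(0)} + b_0\,\bar b'_{(\ell)} + \bar b \otimes \bar b'\right].
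\]
Its image meets $Z''$ exactly in $\psi(B \times \set{o}) = \iota_0(B)$ and $\psi(\set{o} \times B) = \iota_\ell(B)$. Set $Z := Z'' \cup \psi(B \times B)$. By van Kampen's theorem,
\[
\Gamma_w := \pi_1(Z) = (\Gamma * P) \big/ \big\langle\!\big\langle\, [a, w^{-1}a'w] : a,a' \in P \,\big\rangle\!\big\rangle.
\]
Finally, let $D \subset Z$ be the image of the embedding $b \mapsto \psi(b,-b)$, which we use to identify $D$ with $B$. The inclusion $D \hookrightarrow Z$ induces the homomorphism
\[
j: P \to \Gamma_w, \qquad j(a) = a \cdot w^{-1}a^{-1}w.
\]

\begin{lemma}\label{lem:j}
The map $j$ is trivial if $w=1$ in $\Gamma$, and injective otherwise.
\end{lemma}
\begin{proof}
The first assertion is clear. For the second, map $\Gamma * P$ to the wreath product $(\bigoplus_\Gamma P) \rtimes \Gamma$ by sending $P$ to the summand indexed by $1$. All conjugates of $P$ commute there, so this map factors through $\Gamma_w$. If $w \neq 1$, then $a$ and $w^{-1}a^{-1}w$ land in different summands, and their product is nontrivial whenever $a$ is.
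\end{proof}

\subsection{A Twisted Cuspidal Degeneration}\label{ssec:twist}

We now describe the example of Corr\^ea and Koll\'ar \cite{ck} in a form defined over $\QQ$. The point $(3:2:1)$ determines a line bundle $\cL$ on $B$ of order exactly six; fix a trivialization of $\cL^6$ over $\QQ$. In the bundle of lines in $\cL^2 \oplus \cL^3 \oplus \cO_B$, with fiber coordinates $[\xi:\eta:\zeta]$, define
\[
S_t := \set{\eta^2\zeta = \xi^3 + t\zeta^3},
\]
and let $\cS \to \CC$ be the total space of this family. Each $S_t$ contains the section $\set{\xi=\zeta=0} \simeq B$.

Let $C_t \subset \PP^2$ be the plane cubic with the same equation, and let $\cC \to \CC$ be the corresponding total space, which is smooth. Trivializing $\cL$ by local sections whose sixth power is $1$ exhibits $\cS \to B$ as a flat bundle with fiber $\cC$. Its structure group $\mu_6$ acts by $(\xi,\eta) \mapsto (\omega^2\xi,\omega^3\eta)$, and its monodromy $\chi: P \to \mu_6$ is onto because $\cL$ has order six. For $t \neq 0$, the element $\omega$ multiplies the holomorphic form $d\xi/\eta$ on $C_t$ by $\omega^{-1}$. So if $\chi(\gamma)$ generates $\mu_6$, then $\gamma$ acts on $\Lambda := \pi_1(C_t) \simeq \ZZ^2$ with characteristic polynomial $x^2-x+1$. In particular,
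\begin{equation}\label{eq:unit}
\gamma - 1: \Lambda \to \Lambda \quad \text{is an isomorphism.}
\end{equation}

\begin{lemma}\label{lem:S}
Let $\Delta$ be a small closed disc centered at $0$, and let $t \in \Delta - \set{0}$.
\begin{enumerate}
\item The inclusion $S_0 \hookrightarrow \cS_\Delta$ is a homotopy equivalence.
\item We have $\pi_1(S_0) = P$ and $\pi_1(S_t) = \Pi := \Lambda \rtimes P$, where $P$ is carried by the section.
\item We have $H_*(\cS_\Delta,S_t;\ZZ) = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (T1), $C_0 \hookrightarrow \cC_\Delta$ is a homotopy equivalence, and this gives (1). The cuspidal cubic $C_0$ is homeomorphic to a $2$-sphere, so (2) follows from the homotopy sequence of a bundle with a section. The map $H_2(C_t) \to H_2(\cC_\Delta) = H_2(C_0)$ is an isomorphism, because both curves have degree three in $\PP^2$. Thus $H_*(\cC_\Delta,C_t)$ consists of $\Lambda$ in degree two, and the Serre spectral sequence gives $H_i(\cS_\Delta,S_t) = H_{i-2}(P;\Lambda)$. Since $P$ is abelian, $\gamma-1$ induces the zero map on these groups. By \eqref{eq:unit} it also induces an isomorphism, so they vanish.
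\end{proof}

\subsection{Gluing}\label{ssec:glue}

We attach $S_t$ to $Z$ by identifying its section with $D$. Let $\cM$ be the restriction of $\cO_{\PP(R)}(1)$ to $D \simeq B$, which has degree six. Let $\sigma$ be the tuple of sections of $\cM$ given by the coordinates of $R$, and let $\sigma'$ and $\sigma''$ be rational bases for the sections of $\cM \otimes \cL$ and $\cM \otimes \cL^3$. Each of these three tuples embeds $B$. Hence the morphism
\[
(b,[\xi:\eta:\zeta]) \mapsto [\eta\,\sigma(b) : \xi\,\sigma'(b) : \zeta\,\sigma''(b)] \in \PP(R \oplus \CC^6 \oplus \CC^6)
\]
is injective. Its image meets $\PP(R)$ only along the image of the section, which is $D$. We obtain a family of connected projective surfaces, defined over $\QQ$, whose underlying spaces are
\[
E_t = Z \cup_D S_t.
\]

The lines joining two points of a common fiber $E_t$ sweep out a set whose closure has dimension at most $2+2+1+1=6$. Projection from a rational linear space of codimension seven which misses this closure is injective on every fiber. It therefore maps the total space homeomorphically onto a closed subvariety
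\[
\cE \subset \PP^6 \times \CC,
\]
whose fibers we continue to call $E_t$.

\begin{proposition}\label{prop:E}
The family $\cE$ is homotopically constant at every $t_0 \neq 0$. Moreover:
\begin{enumerate}
\item if $w=1$ in $\Gamma$, then $\cE$ is homotopically constant at $0$;
\item if $w \neq 1$ in $\Gamma$, then $\pi_1(E_t)$ is not isomorphic to $\pi_1(E_0)$ for any $t \neq 0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $(\xi,\eta) \mapsto (\lambda^2\xi,\lambda^3\eta)$ carries $S_{t_0}$ to $S_{\lambda^6t_0}$ and fixes the section. So $\cE$ is a fiber bundle over $\CC - \set{0}$, which proves the first claim.

Now let $\Delta$ be a small disc centered at $0$. The space $\cE_\Delta$ is the union of $Z \times \Delta$ and $\cS_\Delta$ along $D \times \Delta$. By Lemma \ref{lem:S}, the inclusion $E_0 \hookrightarrow \cE_\Delta$ is a homotopy equivalence on both pieces and on their intersection, so it is a homotopy equivalence; and $\pi_1(E_0) = \Gamma_w$. For $t \neq 0$, the group $\pi_1(E_t)$ is the pushout of
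\[
\Gamma_w \xleftarrow{\ j\ } P \longrightarrow \Pi.
\]

Suppose that $w=1$. Then $P$ dies in this pushout, and so does every commutator of $\gamma$ with an element of $\Lambda$. By \eqref{eq:unit}, these commutators exhaust $\Lambda$. So $\pi_1(E_t) \to \pi_1(\cE_\Delta) = \Gamma_w$ is an isomorphism. The Mayer-Vietoris sequence gives
\[
H_*(\cE_\Delta,E_t;\ZZ[\Gamma_w]) = H_*(\cS_\Delta,S_t;\ZZ[\Gamma_w]).
\]
Since $j$ is trivial, the coefficient system on the right is a constant free abelian group, and the right side vanishes by Lemma \ref{lem:S}(3). Whitehead's theorem now gives (1).

Suppose instead that $w \neq 1$. By Lemma \ref{lem:j}, the pushout is an amalgamated free product. As $P$ is a retract of $\Pi$, the Mayer-Vietoris sequence for its group homology breaks into short exact sequences. The second rational Betti numbers, which are finite for finitely presented groups, therefore satisfy
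\[
b_2(\pi_1E_t) = b_2(\Gamma_w) + b_2(\Pi) - b_2(P).
\]
Here $b_2(P)=1$. The group $\Pi$ has the normal subgroup $\Lambda \times \ker\chi \simeq \ZZ^4$, and a generator of the quotient $\mu_6$ acts on it with eigenvalues $\omega,\bar\omega,1,1$ for a primitive sixth root of unity $\omega$. Counting invariants in $\bigwedge^2\CC^4$ gives $b_2(\Pi) = 2$. Thus $b_2(\pi_1E_t) = b_2(\pi_1E_0)+1$, which proves (2).
\end{proof}

\begin{remark}
The same Mayer-Vietoris argument with $\ZZ$ coefficients shows that $E_t \hookrightarrow \cE_\Delta$ is a homology equivalence for every word $w$. So the cobordism $V$ from the proof of Theorem \ref{thm:trivial} is always an integral homology cobordism. It is an $h$-cobordism only when $w=1$.
\end{remark}

\section{Passing to Hypersurfaces}\label{sec:hyper}

Our next task is to replace an arbitrary family of germs by a family of hypersurfaces. The hypersurface must remember the topology of the given zero set, but nothing else about its equations.

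\subsection{A Cubic Form}

Fix $q \geq 2$, and let $\VV$ be the vector space of triples $v = (y,A,z)$, where $y \in \CC^2$, $z \in \CC^q$, and $A$ is a $2 \times q$ matrix. Define a cubic form $\Theta$ and a linear map $u: \VV \to \CC^{q-1}$ by
\[
\Theta(v) := y^TAz \qquad \text{and} \qquad u_i(v) := A_{2,i+1} - A_{1,i}.
\]
For $\lambda \in \CC^{q-1}$ we have $\sum_i \lambda_iu_i = \mathrm{tr}(U_\lambda^TA)$, where
\[
U_\lambda = \begin{bmatrix} -\lambda_1 & -\lambda_2 & \cdots & -\lambda_{q-1} & 0 \\ 0 & \lambda_1 & \cdots & \lambda_{q-2} & \lambda_{q-1} \end{bmatrix}.
\]
If $\lambda \neq 0$, the first nonzero entries of the two rows occur in different columns, so $U_\lambda$ has rank two.

\begin{lemma}\label{lem:fields}
Near each $v \neq 0$ in $\VV$ there are holomorphic vector fields $\theta_1,\ldots,\theta_{q-1}$ with $\theta_i\Theta = 0$ and $\theta_iu_j = \delta_{ij}$.
\end{lemma}
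\begin{proof}
The following polynomial vector fields annihilate $\Theta$. Here $a \in \CC^2$, $b \in \CC^q$ and the $q \times q$ matrix $N$ are arbitrary, $\set{\varepsilon_i}$ is the standard basis of $\CC^q$, and unlisted components are zero:
\[
\text{(i) } \dot A = (y_2,-y_1)^Tb^T; \qquad \text{(ii) } \dot A = a\,(z_i\varepsilon_j - z_j\varepsilon_i)^T; \qquad \text{(iii) } \dot A = AN,\ \dot z = -Nz.
\]
Suppose that $\sum_i\lambda_iu_i$ vanishes on all their values at $v$, with $\lambda \neq 0$. From (i) we get $U_\lambda^T(y_2,-y_1)^T = 0$, so $y=0$. If $z \neq 0$, then (ii) shows that $U_\lambda$ kills a hyperplane, which is impossible; so $z=0$. From (iii) we get $U_\lambda^TA = 0$, so $A=0$. Hence for $v \neq 0$, the images under $u$ of these values span $\CC^{q-1}$. Choose $q-1$ of the fields whose images form a basis, and invert the resulting matrix near $v$.
\end{proof}

Call a pair $(\alpha,\beta)$ in $\CC^{q-1}$ {\bf admissible} if either the segment $[\alpha,\beta]$ misses the origin, or $\alpha=\beta=0$.

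\begin{lemma}\label{lem:transport}
For admissible pairs there are homeomorphisms $T_{\alpha,\beta}: u^{-1}(\alpha) \to u^{-1}(\beta)$ which preserve $\Theta$, such that $T_{0,0} = \id$, $T_{\beta,\alpha} = T_{\alpha,\beta}^{-1}$, and $T_{\alpha,\beta}(v)$ is continuous in $(\alpha,\beta,v)$.
\end{lemma}
\begin{proof}
Regard the fields of Lemma \ref{lem:fields} as $\VV$-valued functions, and patch them along the unit sphere of $\VV$ by a smooth partition of unity. Extend the results to $\VV - \set{0}$ so that they are constant on real rays. Since $\Theta$ is homogeneous and $u$ is linear, we obtain bounded smooth functions $\theta_i: \VV - \set{0} \to \VV$ with $d\Theta_v(\theta_i(v)) = 0$ and $u_j(\theta_i(v)) = \delta_{ij}$.

If $[\alpha,\beta]$ misses the origin, let $T_{\alpha,\beta}$ be the time-one map of the equation $\dot v = \sum_i(\beta_i-\alpha_i)\,\theta_i(v)$. A trajectory starting in $u^{-1}(\alpha)$ has bounded speed, and its image under $u$ runs along $[\alpha,\beta]$. So it stays away from $0$ and exists up to time one. The map preserves $\Theta$, has inverse $T_{\beta,\alpha}$, and depends continuously on the data. Finally, there is a constant $c_0$ with
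\[
|T_{\alpha,\beta}(v) - v| \leq c_0\,|\beta-\alpha|,
\]
and this gives continuity at $\alpha=\beta=0$.
\end{proof}

\subsection{The Associated Hypersurface}\label{ssec:assoc}

Let $\cX \subset \CC^m \times \CC$ be any family of germs, given as the zero set of $f_1,\ldots,f_a$. Write $x = (x',x'') \in \CC^m \times \CC^m$, and set
\[
g(x,t) := (f_1(x',t),\ldots,f_a(x',t),x'') \in \CC^h, \qquad h := a+m.
\]
We identify $\cX$ with the zero set of $g$. Take $q := 2h+1$, so that $u$ has values in $\CC^h \times \CC^h$, and define
\[
\Omega := \set{(x,v,t) \mid u(v) = (g(x,t),0)}, \qquad F(x,v,t) := \Theta(v).
\]
The functions $x$, $y$, $z$, $a_0 := A_{21}$ and $a_i := A_{1i}$ for $1 \leq i \leq q$, together with $t$, identify $\Omega$ with $\CC^n \times \CC$ for $n = 2m+2q+3$. In these coordinates,
\begin{equation}\label{eq:F}
F = \sum_{i=1}^q (y_1a_i + y_2a_{i-1})\,z_i \;+\; y_2\sum_{i=1}^h g_i(x,t)\,z_{i+1}.
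\end{equation}
Let $\cH := \set{F=0}$, with fibers $H_t$. The locus $\set{v=0} \subset \cH$ is a copy of $\cX$, which we call the {\bf core} of $\cH$; likewise, $X_t$ is the core of $H_t$.

When $y$ and $z$ are nonzero, the matrix $yz^T$ has rank one and so differs from every $U_\lambda$. Therefore,
\begin{equation}\label{eq:nonzero}
\text{for } y,z \neq 0, \text{ the form } A \mapsto y^TAz \text{ does not vanish on } \set{A \mid u(A) = 0}.
\end{equation}
It follows that the critical set of $F_t$ lies in $\set{y=0} \cup \set{z=0}$, which has codimension two. So each $F_t$ is reduced.

\begin{proposition}\label{prop:up}
If $\cX$ is topologically trivial at $t_0$, then $F$ is right-trivial at $t_0$. Similarly, if $(X_s,0)$ and $(X_t,0)$ are homeomorphic, then $F_t \circ \Psi = F_s$ for a germ of a homeomorphism $\Psi$ of $(\CC^n,0)$.
\end{proposition}
\begin{proof}
We first make the trivialization ambient, using Klee's trick \cite{klee}. Represent it by a homeomorphism $(x',t) \mapsto (\phi_t(x'),t)$ between compact neighbourhoods of $(0,t_0)$ in $X_{t_0} \times \CC$ and in $\cX$. By Tietze's theorem, $\phi_t$ and $\phi_t^{-1}$ extend to maps $\phi_t^+$ and $\phi_t^-$ from $\CC^m$ to itself, continuous jointly with $t$. Then
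\[
\Phi_t(x',x'') := \left(x'' + \phi_t^+(x'),\; x' - \phi_t^-\big(x'' + \phi_t^+(x')\big)\right)
\]
is a composite of two shears and a swap. So it defines a homeomorphism of $\CC^{2m} \times \CC$, and this homeomorphism extends the given trivialization. For $(x,t)$ near $(0,t_0)$, the vectors
\[
b := g(x,t_0) \qquad \text{and} \qquad b' := g(\Phi_t(x),t)
\]
are therefore either both zero or both nonzero. In either case, the pairs $((b,0),(0,b'))$ and $((0,b'),(b',0))$ are admissible. Define a germ $\Psi_t: \Omega_{t_0} \to \Omega_t$ by
\[
\Psi_t(x,v) := \left(\Phi_t(x),\; T_{(0,b'),(b',0)} \circ T_{(b,0),(0,b')}(v)\right).
\]
By Lemma \ref{lem:transport}, this map and its inverse are continuous jointly with $t$. It fixes the origin and satisfies $F_t \circ \Psi_t = F_{t_0}$. The second assertion is the same argument without the parameter.
\end{proof}

\begin{proposition}\label{prop:down}
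Any homeomorphism from an open subset of $H_s$ to an open subset of $H_t$ matches the points of their cores. The same holds for any homeomorphism between open subsets of $\cH$.
\end{proposition}
\begin{proof}
By Alexander duality, the local homology of $H_t$ at a point $p = (x,v)$ determines the rational homology of $\Lk_p(\Omega_t,H_t)$. So it suffices to prove that
\[
H_{2q+3}(\Lk_p(\Omega_t,H_t);\QQ) \neq 0 \quad \text{if and only if} \quad v=0.
\]
The proof for $\cH$ is identical, with $t$ counted among the variables $x$.

Assume that $v=0$, so $g(x,t)=0$. For unit vectors $y$ and $z$, let $A(y,z)$ be the matrix of least norm with $u(A)=0$ and $y^TAz=1$. It exists and is continuous by \eqref{eq:nonzero}. The rule
\[
(y,z,\omega) \mapsto \left(x,\ \epsilon\cdot(y,\omega A(y,z),z)\right)
\]
maps $S^3 \times S^{2q-1} \times S^1$ into $\Omega_t - H_t$, arbitrarily close to $p$ when $\epsilon$ is small. Its composite with
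\[
(y,z,F): \Omega_t - H_t \to (\CC^2 - \set{0}) \times (\CC^q - \set{0}) \times (\CC - \set{0})
\]
is a homotopy equivalence. So the fundamental class gives a nonzero class of degree $2q+3$.

Assume now that $v \neq 0$. Composing the flows of the fields in Lemma \ref{lem:fields} gives holomorphic coordinates $(u,v')$ near $v$ in which $\Theta$ depends only on $v'$. Then $(x,v')$ are coordinates on $\Omega_t$ near $p$, and hence $\Lk_p(\Omega_t,H_t)$ is homotopy equivalent to $\Lk_v(\VV,\set{\Theta=0})$. We claim that in suitable coordinates near $v$, the function $\Theta$ involves at most $2q+1$ variables.
\begin{enumerate}
\item If $y \neq 0$, use the $2q$ independent functions $A^Ty$ and $z$.
\item If $z \neq 0$, use the four independent functions $y$ and $Az$.
\item If $A \neq 0$, we may permute rows and columns so that $A_{11} \neq 0$. Then
\[
\Theta = \Big(y_1 + \tfrac{A_{21}}{A_{11}}y_2\Big)\Big(\sum_{i} A_{1i}z_i\Big) + y_2\sum_{i \geq 2}\Big(A_{2i} - \tfrac{A_{21}A_{1i}}{A_{11}}\Big)z_i,
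\]
which involves $2+1+2(q-1) = 2q+1$ independent functions.
\end{enumerate}
The complement of a hypersurface in a ball of $\CC^{2q+1}$ is a Stein manifold, so it has no homology above degree $2q+1$. This completes the proof.
\end{proof}

\section{The Reduction}\label{sec:reduction}

\subsection{The Algorithm} The complex $K$ is fixed once and for all. The following procedure collects our constructions.

\medskip
\begin{center}
\begin{tabular}{|r|l|}
\hline
~ & {\bf Encode}$(w)$ \\
\hline
~ & {\bf Input:} A word $w$ in the generators of $\Gamma$. \\
~ & {\bf Output:} A family of isolated singularities $\cX$ and a polynomial $F$. \\
\hline
1 & {\bf Write} $w$ as a closed edge path in $K$ \\
2 & {\bf Compute} the family $Z \cup_D S_t$ of Section \ref{ssec:glue} \\
3 & {\bf Project} it to $\cE \subset \PP^6 \times \CC$ \\
4 & {\bf Choose} $8$ equations for $\cE$ of equal degree in $p$ \\
5 & {\bf Compute} the contraction $\cX \subset \CC^{98} \times \CC$ of $\cE$ \\
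6 & {\bf Choose} $100$ equations for $\cX$ \\
7 & {\bf Return} $\cX$ and the polynomial $F$ of \eqref{eq:F} \\
\hline
\end{tabular}
\end{center}
\medskip

All images and secant varieties here are computed over $\QQ$ by elimination. For Lines 4 and 6, recall that on a variety of dimension $e$, the common zero set of finitely many sections of a line bundle is also the zero set of $e+1$ general linear combinations of them. The general choices in Lines 3, 4 and 6 are found by enumerating rational candidates and testing each one with a Gr\"obner basis computation. So {\bf Encode} terminates. In Line 5 we have $k=6$ and $r=14$, so $m=98$ and the fibers of $\cX$ have dimension $12$. In Line 7 we have $h=198$ and $q=397$, so $n=993$.

\subsection{Correctness} Let $\cX$ and $F$ be the output of {\bf Encode}$(w)$, and let $\cH = \set{F=0}$.

\begin{proposition}\label{prop:away}
For every word $w$ and every $t_0 \neq 0$, the family $\cX$ is topologically trivial and $F$ is right-trivial at $t_0$. Moreover, $Y$ is precisely the set of points at which $\cX$ is not a topological manifold.
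\end{proposition}
\begin{proof}
The first assertion combines Proposition \ref{prop:E}, Theorem \ref{thm:trivial} and Proposition \ref{prop:up}. It shows that $\cX$ is homeomorphic to $X_t \times \CC$ near $(0,t)$ for $t \neq 0$. By Proposition \ref{prop:contract}(2), the local homology of $\cX$ at this point in degree five is $H_2(E_t)$. This group is nonzero, since $E_t$ is projective of positive dimension. But $\cX - Y$ is dense in $\cX$ and is a manifold of real dimension $26$. So $\cX$ is not a manifold at any point of $Y - \set{0}$, and hence not at the origin either.
\end{proof}

\begin{proof}[Proof of the main theorem]
If $w=1$, then $\cE$ is homotopically constant at $0$ by Proposition \ref{prop:E}(1). Assertion (1) follows from Theorem \ref{thm:trivial} and Proposition \ref{prop:up}.

If $w \neq 1$ and $t \neq 0$, then $\Lk_0(X_t,0)$ and $\Lk_0(X_0,0)$ have non-isomorphic fundamental groups, by Propositions \ref{prop:contract}(2) and \ref{prop:E}(2). So $(X_t,0)$ and $(X_0,0)$ are not homeomorphic. By Proposition \ref{prop:down}, neither are $(H_t,0)$ and $(H_0,0)$. This proves (2).

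For (3), first let $w=1$. The origin then has a neighbourhood in $\cH$ which is the product of a disc with a neighbourhood in $H_0$. An isotopy of the disc factor, cut off to have compact support, moves the origin and extends by the identity to $\overline{\cH}$. So the origin is not an orbit by itself.

Now let $w \neq 1$, and suppose that $(\cH,0)$ is homeomorphic to $(\cH,p)$ for some $p \in \cH$. By Proposition \ref{prop:down}, the point $p$ lies in the core and $(\cX,0)$ is homeomorphic to $(\cX,p)$. By Proposition \ref{prop:away}, this homeomorphism preserves $Y$. Thus $p = (0,t)$ for some $t$, and Proposition \ref{prop:contract}(2) gives $\pi_1(E_t) \simeq \pi_1(E_0)$. Hence $t=0$. It follows that the path traced by the origin under any isotopy of $\overline{\cH}$ lies in the union of the origin with the hyperplane at infinity. Such a path is constant, so the origin is an orbit.

Finally, let $\Gamma$ have unsolvable word problem. An algorithm deciding any notion of equisingularity between right-triviality and constant type for $F$, or between topological triviality and constant type for $\cX$, would solve the word problem by (1) and (2). So would an algorithm producing the topological strata of $\overline{\cH}$ as constructible sets, by (3).
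\end{proof}

\section{Numerical and Algebraic Criteria}\label{sec:criteria}

Whitney equisingularity is characterized by the constancy of polar multiplicities \cite{teissier}, and topological equisingularity of isolated hypersurface singularities by the constancy of the Milnor number. These criteria are computable, and they are unaffected by automorphisms of the ground field. We conclude by showing that a general criterion for constancy of topological type can have neither property. Below, {\em equisingular} refers to any fixed notion between right-triviality and constant type.

\begin{corollary}\label{cor:invariants}
There is no function $\nu$ on polynomials in $993$ variables, taking finite lists of integers as values and computable on polynomials with rational coefficients, such that a family $F$ of reduced hypersurface germs is equisingular at $t_0$ if and only if $\nu(F_t)$ is constant near $t_0$.
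\end{corollary}
\begin{proof}
Let $F$ be the output of {\bf Encode}$(w)$. By Proposition \ref{prop:away}, such a function $\nu(F_t)$ would be locally constant, and hence constant, on $\CC - \set{0}$. Then $w=1$ if and only if $\nu(F_0) = \nu(F_1)$, which would solve the word problem.
\end{proof}

Our last result uses a theorem of Gonz\'alez-Diez and Jaikin-Zapirain \cite{gj}: for every $\tau \in \mathrm{Gal}(\overline{\QQ}/\QQ)$ other than the identity and complex conjugation, there is a Beauville surface $S$ over $\overline{\QQ}$ such that $\pi_1(S)$ and $\pi_1(\tau S)$ are not isomorphic. The fundamental group of a Beauville surface acts faithfully on the bidisc and contains a product of two cocompact Fuchsian groups, so it has trivial center.

\begin{proposition}\label{prop:galois}
There are a polynomial $F(x,t)$ over $\overline{\QQ}$ and an element $\sigma \in \mathrm{Gal}(\overline{\QQ}/\QQ)$ such that:
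\begin{enumerate}
\item every germ $F_t$ is reduced and topologically right-equivalent to $F_0$;
\item the family $\set{F=0}$ is not topologically trivial at $0$; and,
\item the conjugate family $\set{\sigma F = 0}$ does not have constant type at $0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $c$ denote complex conjugation. Choose $\sigma$ with $\tau := \sigma c\sigma^{-1} \neq c$, and let $S$ be as above. Let $C \subset \CC^e$ be the affine cone over a projective embedding of $\sigma^{-1}S$, and let $\lambda: \CC^e \to \CC^3$ be a rational linear map which is finite on $C$. Define a closed subvariety of $\CC^e \times \CC^3 \times \CC$ by
\[
\cX := \set{(tx,\lambda(x),t) \mid x \in C,\ t \in \CC} \;\cup\; \left(\set{0} \times \CC^3 \times \CC\right) \;\cup\; \left(cC \times \set{0} \times \set{0}\right),
\]
and let $F$ be the associated polynomial \eqref{eq:F}. For $t \neq 0$, the fiber $X_t$ consists of a copy of $C$ and a copy of $\CC^3$ meeting only at the origin. The fiber $X_0$ has the same description with $cC$ in place of $C$. Complex conjugation is a homeomorphism, so (1) follows from Proposition \ref{prop:up}.

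The set $\cX$ has a three-dimensional component through the origin, whereas $X_0 \times \CC$ has pure dimension four. So their germs are not homeomorphic, and (2) follows from Proposition \ref{prop:down}.

Finally, $\sigma F$ is associated to $\sigma\cX$. The fibers of this family contain the cone over $S$ when $t \neq 0$, and the cone over $\sigma c\sigma^{-1}S = \tau S$ when $t=0$. The link of each fiber is the disjoint union of a sphere and a circle bundle over the corresponding surface. The fundamental group of that surface is recovered as the quotient of the fundamental group of the circle bundle by its center. So the special and general germs of $\sigma\cX$ are not homeomorphic, and (3) follows from Proposition \ref{prop:down}.
\end{proof}

\end{document}
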